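\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amscd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\db}{\overline\partial}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\pD}{{}^{p}D}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Closed range on complements of analytic sets]{Closed range for $\overline\partial$ on the complement of an arbitrary analytic set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dolbeault cohomology of the complement of any closed analytic subset $A$ of a Stein manifold is separated in every bidegree. This answers a question of Col\c{t}oiu. We deduce that a compactly supported $\db$-equation on the complement has a compactly supported solution there as soon as it has solutions, supported in a fixed compact set, that vanish to arbitrarily high order on $A$. We also prove separation for every vector bundle on $\PP^n$ restricted to any Zariski open set.
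\end{abstract}

\maketitle

\section{Introduction}

The Dolbeault groups of a complex manifold are quotients of Fr\'echet spaces. They are separated (Hausdorff) exactly when $\db$ has closed range, which is the hypothesis of Serre's duality theorem \cite{Se}. This can fail for simple domains in $\CC^2$; see \cite{Se}, \cite{LS}. In \cite[Section 4]{C}, Col\c{t}oiu asks whether the groups $H^q(\CC^n\setminus A,\cO)$ are separated for every closed analytic set $A\subset\CC^n$. He records that the answer is affirmative for $q=1$, by a result of Trautmann.

Let $X$ be a connected Stein manifold of dimension $n\ge1$ and $A$ a non-empty proper closed analytic subset. The singularities of $A$ are arbitrary, and it may have infinitely many components, of different dimensions. Let $E$ be a holomorphic vector bundle on $X$. We write $\cE^{p,q}(X\setminus A,E)$ for the Fr\'echet space of smooth $E$-valued $(p,q)$ forms on $X\setminus A$. Our main result answers the question in all degrees.

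\begin{theorem}\label{main}
For all $p\ge0$ and $q\ge1$ the operator
$$\db:\cE^{p,q-1}(X\setminus A,E)\to\cE^{p,q}(X\setminus A,E)$$
has closed range. Thus all the groups $H^q(X\setminus A,\Omega^p\otimes E)$ are Fr\'echet spaces.
\end{theorem}

Fix Hermitian metrics on $X$ and $E$, and let $d_A$ be the distance to $A$. Combining Theorem \ref{main} with an approximation result, we can pass from solutions that vanish to high order on $A$ to solutions that vanish near $A$.

\begin{theorem}\label{formal}
Let $1\le q\le n$ and let $f$ be a smooth $\db$-closed $E$-valued $(p,q)$ form with compact support in $X\setminus A$. Suppose that there is a compact set $K\subset X$ such that, for every positive integer $N$, the equation $\db u_N=f$ has a solution on $X\setminus A$ which vanishes outside $K$ and satisfies
$$\int_{K\setminus A}|u_N|^2\,d_A^{-N}\,dV<\infty .$$
Then $\db u=f$ has a smooth solution with compact support in $X\setminus A$.
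\end{theorem}

There is also a projective version of Theorem \ref{main}.

\begin{theorem}\label{proj}
Let $A$ be any algebraic subset of $\PP^n$ and $E$ any holomorphic vector bundle on $\PP^n$. Then $H^q(\PP^n\setminus A,E)$ is separated for every $q$.
\end{theorem}

Let us compare these statements with earlier work. By Scheja's theorem \cite{Sch}, $H^q(X\setminus A,E)=0$ for $0<q<\operatorname{codim}A-1$. Siu and Trautmann \cite{ST} proved, for a coherent sheaf $\mathcal F$ on a complex space, that the groups $H^\nu_A(X,\mathcal F)$ are separated for $\nu\le q$ if the sheaves $\mathcal H^\nu_A(\mathcal F)$ are coherent for $\nu\le q$. For a vector bundle on a manifold, these sheaves are coherent only when they vanish. Separation theorems for other classes of domains can be found in \cite{Tr} and \cite{LS}, and in the presence of a group action in \cite{KSch} and \cite{W}. To our knowledge, the question had remained open for $q\ge2$. Theorem \ref{main} fails for normal Stein spaces, and Theorem \ref{proj} fails for general projective manifolds; see Section 6.

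We prove Theorem \ref{main} by formulating it for all constructible complexes and cutting such a complex in two with the perverse truncation. One half does not contribute, by a vanishing theorem which rests on a retraction argument of Bloom and Herrera \cite{BH}. The contribution of the other half is detected by Laurent coefficients along smooth strata. The local relation between perverse sheaves and local cohomology is well known from the Riemann--Hilbert correspondence of Kashiwara and Mebkhout. See \cite{RSW} and \cite{BBLSZ} for its use in vanishing theorems, and \cite{PS} for topologies on solution complexes.

Section 2 collects the tools, and Section 3 contains the proof of Theorem \ref{main}. Theorems \ref{formal} and \ref{proj} are proved in Sections 4 and 5. In Section 6 we discuss the hypotheses. Two standard lemmata about submanifolds are proved in the appendix.

\section{Preliminaries}

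Unless a ring is indicated, sheaves, morphisms and tensor products of complexes of sheaves are taken over $\CC$. We write $D^b(X)$ for the bounded derived category of such sheaves, and $\Hom$ for its morphisms. On a product, $F\boxtimes G$ means $p_1^{-1}F\otimes_\CC p_2^{-1}G$. If $L$ is a sheaf on a locally closed set $S$, then $L_S$ is its extension by zero.

\subsection{Constructible complexes}
Let $X$ be a complex manifold of dimension $n$. Let $D^b_c(X)\subset D^b(X)$ consist of the complexes whose cohomology sheaves are locally constant of finite rank along a locally finite complex analytic stratification. It contains $\CC_{X\setminus A}$ and is stable under Verdier duality $\mathbb D$. One sets
\begin{align*}
\pD^{\le0}&=\{F\in D^b_c(X):\ \dim\supp\mathcal H^{-k}(F)\le k\ \text{ for all }k\},\\
\pD^{\ge0}&=\{F\in D^b_c(X):\ \mathbb DF\in\pD^{\le0}\},
\end{align*}
where $\dim\emptyset=-\infty$. Objects of the intersection are called perverse. We use two facts.

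\smallskip\noindent
(a) These subcategories form a $t$-structure (\cite{BBD}, \cite[Section 10.3]{KS}). In particular, each $F\in D^b_c(X)$ gives rise to distinguished triangles
\begin{equation}\label{trunc}
F'\to F\to F''\xrightarrow{+1},\qquad F'''\to F'\to P\xrightarrow{+1},
\end{equation}
where $F'$ and $F'''[-1]$ lie in $\pD^{\le0}$, $F''[1]$ lies in $\pD^{\ge0}$, and $P$ is perverse.

\smallskip\noindent
(b) Let $\Delta\subset X\times X$ be the diagonal. For $F\in D^b_c(X)$ and $G\in D^b(X)$,
\begin{equation}\label{diag}
\Hom(F,G[i])\cong H^i_\Delta(X\times X,\ \mathbb DF\boxtimes G).
\end{equation}
Indeed, $\mathbb DF\boxtimes G\cong R\mathcal Hom(p_1^{-1}F,p_2^!G)$ by \cite[Proposition 3.4.4]{KS}. If $\delta$ is the diagonal embedding, $\delta^!$ of the right side is $R\mathcal Hom(F,G)$ by \cite[Proposition 3.1.13]{KS}.

\smallskip
We call a sheaf \emph{elementary of dimension $d$} if it has the form $L_S$, where $L$ is a local system on $S=Z\setminus B$, the set $Z\subset X$ is closed analytic of pure dimension $d$, and $B\subset Z$ is a nowhere dense closed analytic set containing $\operatorname{Sing}Z$. The rank of $L$ is finite, but may depend on the component of $S$.

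\begin{lemma}\label{dev}
Every $F\in\pD^{\le0}$ is obtained by finitely many extensions from complexes $L_S[k]$, with $L_S$ elementary of dimension at most $k$.
\end{lemma}

\begin{proof}
The complex $F$ is an iterated extension of the $\mathcal H^{-k}(F)[k]$. So consider a constructible sheaf $G$ whose support $Y$ has dimension $d\le k$. Let $Z$ be the union of the $d$-dimensional components of $Y$. There is a nowhere dense closed analytic set $B\subset Z$, containing $Z\cap\operatorname{Sing}Y$, such that $G$ is locally constant on $S=Z\setminus B$. Since $S$ is open in $Y$, the elementary sheaf $(G|_S)_S$ is a subsheaf of $G$. The quotient is constructible with support of dimension less than $d$, and we conclude by induction on $d$.
\end{proof}

\subsection{Reduction to domains in $\CC^n$}\label{red}
Embed the Stein manifold $X$ as a closed submanifold of some $\CC^{n'}$. By Docquier and Grauert \cite{DG}, it has a connected Stein neighborhood $X'$ with a holomorphic retraction $\rho:X'\to X$. Put $A'=\rho^{-1}(A)$. Pull-back by $\rho$ and restriction to $X$ are continuous and commute with $\db$. They exhibit the Dolbeault complex of $X\setminus A$ as a topological direct summand of that of $X'\setminus A'$. Moreover, $\Lambda^pT^*X\otimes E$ is a holomorphic direct summand of a trivial bundle, since $X$ is Stein.

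It therefore suffices to prove Theorem \ref{main} for scalar $(0,q)$ forms on a pseudoconvex domain in $\CC^n$.

\subsection{A pairing}
Let $X\subset\CC^n$ be open. Integration against $dz=dz_1\wedge\dots\wedge dz_n$ defines a map $\int:H^n_c(X,\cO)\to\CC$. For $F\in D^b(X)$ put
$$T(F)=\Hom(F,\cO[n]),\qquad T_c(F)=H^0_c(X,F\otimes\cO).$$
An element $\xi\in T(F)$, followed by multiplication, gives a morphism $F\otimes\cO\to\cO[n]$. For $\eta\in T_c(F)$, let $\langle\xi,\eta\rangle$ be the integral of the image of $\eta$ under this morphism. For every $\beta:F'\to F$ and $\eta'\in T_c(F')$ we have
\begin{equation}\label{nat}
\langle\xi\circ\beta,\eta'\rangle=\langle\xi,\beta_*\eta'\rangle .
\end{equation}
Likewise, restriction of $\xi$ to an open subset is adjoint to extension of $\eta$ by zero.

\begin{definition}
The complex $F$ is detected if $\xi=0$ is the only element of $T(F)$ with $\langle\xi,\eta\rangle=0$ for all $\eta\in T_c(F)$.
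\end{definition}

This notion involves no topology. It does not change if $dz$ is multiplied by a nowhere vanishing holomorphic function, so it is independent of coordinates.

\begin{lemma}\label{sep}
Let $U\subset X$ be open. If $\CC_U[n-q]$ is detected, then $H^q(U,\cO)$ is separated.
\end{lemma}

\begin{proof}
For this complex $T=H^q(U,\cO)$ and $T_c=H^{n-q}_c(U,\cO)$. Up to sign, the pairing is given on Dolbeault representatives by $\int_U f\wedge\varphi\wedge dz$. If $f$ is a limit of exact forms, this integral vanishes for every closed $\varphi$ with compact support. Hence $f$ is exact.
\end{proof}

\subsection{Desingularization and logarithmic connections}\label{desing}
Let $L_S$, with $S=Z\setminus B$, be elementary of dimension $d$. By Hironaka's theorem (see \cite{BM}), there are a $d$-dimensional manifold $\tilde Z$ and a proper holomorphic map $\pi:\tilde Z\to Z$, biholomorphic over $S$, such that $\tilde B=\pi^{-1}(B)$ is a divisor with normal crossings. We identify $S$ with $\tilde Z\setminus\tilde B$.

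By Deligne \cite[Chapter II, Proposition 5.4]{D}, the flat bundle defined by $L$ extends to a holomorphic bundle $\mathcal L$ on $\tilde Z$, with an integrable logarithmic connection $\nabla$ whose residues have eigenvalues of real part in $(0,1]$. Explicitly, in local coordinates with $\tilde B=\{x_1\cdots x_m=0\}$, there is a frame of $\mathcal L$ in which
\begin{equation}\label{conn}
\nabla=d+\sum_{i=1}^m R_i\,\frac{dx_i}{x_i}.
\end{equation}
The $R_i$ are commuting constant matrices with eigenvalues of positive real part. When $L$ is constant of rank one, $\mathcal L$ is the ideal sheaf of $\tilde B$.

\section{Proof of Theorem \ref{main}}

Throughout this section $X$ is a pseudoconvex open subset of $\CC^n$. By Section \ref{red} and Lemma \ref{sep}, Theorem \ref{main} follows from the case $F=\CC_{X\setminus A}[n-q]$ of the next statement.

\begin{theorem}\label{det}
Every $F\in D^b_c(X)$ is detected.
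\end{theorem}

\medskip\noindent{\bf Part A: Complexes in $\pD^{\ge0}$.}

\begin{lemma}\label{stein}
Let $L_S$ be elementary of dimension $d$, and let $W\subset X\times X$ be a Stein open set. Then $H^j(W,L_S\boxtimes\cO_X)=0$ for $j>d$.
\end{lemma}

\begin{proof}
We use the notation of Section \ref{desing}. On $\tilde Z\times X$ consider the locally free analytic sheaves
$$\mathcal K^r=p_1^*\big(\Omega^r_{\tilde Z}(\log\tilde B)\otimes_{\cO_{\tilde Z}}\mathcal L\big),\qquad 0\le r\le d .$$
They form a complex under $\nabla$, acting in the first variable. Let $\tilde G$ be the extension by zero of $L\boxtimes\cO_X$ from $S\times X$ to $\tilde Z\times X$. We claim that the inclusion $\tilde G\to\mathcal K^\bullet$ is a quasi-isomorphism.

Over $S\times X$ this is the holomorphic Poincar\'e lemma with parameters. At a point of $\tilde B\times X$ we must show that the stalk of $\mathcal K^\bullet$ is exact. Take coordinates centered at the point and a frame as in \eqref{conn}, and let $\iota$ be contraction with $x_1\partial/\partial x_1$. Write forms in terms of $dx_i/x_i$ for $i\le m$ and $dx_i$ for $i>m$. Then the chain map $\nabla\iota+\iota\nabla$ acts on each coefficient as $x_1\partial/\partial x_1+R_1$, that is, by
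$$\sum_{k\ge0}x_1^k\,h_k\longmapsto\sum_{k\ge0}x_1^k\,(k+R_1)h_k ,$$
where the $h_k$ are holomorphic in the remaining variables. The matrices $k+R_1$ are invertible, with inverses bounded independently of $k$. So this map is bijective on convergent power series. It is also homotopic to zero, which proves the claim.

Put $G=L_S\boxtimes\cO_X$. The map $\Pi=\pi\times\mathrm{id}:\tilde Z\times X\to X\times X$ is proper. It is injective on $S\times X$, and $\tilde G$ is zero on the fibers over $B\times X$. Proper base change gives $G=\Pi_*\tilde G\cong R\Pi_*\tilde G$. We obtain a commutative diagram in the derived category
$$\begin{CD}
G @>>> \Pi_*\mathcal K^\bullet\\
@V{\cong}VV @VVV\\
R\Pi_*\tilde G @>{\cong}>> R\Pi_*\mathcal K^\bullet
\end{CD}$$
in which $\Pi_*\mathcal K^\bullet$ is the direct image taken term by term. As in \cite{BH}, it follows that the upper arrow has a left inverse. Hence $H^j(W,G)$ injects into the hypercohomology $H^j(W,\Pi_*\mathcal K^\bullet)$.

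Each $\Pi_*\mathcal K^r$ is coherent, by Grauert's direct image theorem. By Cartan's Theorem B, the hypercohomology is the cohomology of $\Gamma(W,\Pi_*\mathcal K^\bullet)$. This complex has no terms in degrees above $d$.
\end{proof}

\begin{proposition}\label{upper}
If $F\in\pD^{\ge0}$, then $\Hom(F,\cO[i])=0$ for $i>n$.
\end{proposition}

\begin{proof}
Put $Q=\mathbb DF\boxtimes\cO$. Since $\mathbb DF\in\pD^{\le0}$, Lemmata \ref{dev} and \ref{stein} give $H^j(W,Q)=0$ for $j>0$ and every Stein open set $W\subset X\times X$.

The complement of $\Delta$ is the union of the $n$ sets $\{(z,z'):z_a\ne z'_a\}$. These sets and all their intersections are Stein. By Mayer--Vietoris, $H^j((X\times X)\setminus\Delta,Q)=0$ for $j\ge n$. For $i>n$, the outer terms of the exact sequence
$$H^{i-1}((X\times X)\setminus\Delta,Q)\to H^i_\Delta(X\times X,Q)\to H^i(X\times X,Q)$$
therefore vanish. Now apply \eqref{diag}.
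\end{proof}

\medskip\noindent{\bf Part B: Complexes in $\pD^{\le0}$.}

\begin{proposition}\label{lower}
Let $F\in\pD^{\le0}$. Then:
\begin{enumerate}
\item[(i)] $\Hom(F,\cO[i])=0$ for $i<n$;
\item[(ii)] $H^j_c(X,F\otimes\cO)=0$ for $j>0$;
\item[(iii)] $F$ is detected.
\end{enumerate}
\end{proposition}

\begin{proof}
First let $F=L_S[k]$, with $S=Z\setminus B$ of dimension $d\le k$. We have
$$H^j_c(X,F\otimes\cO)=H^{j+k}_c(S,L\otimes\cO_X|_S),$$
so (ii) is Lemma \ref{app1}.

Since $F$ is extended by zero from $X\setminus B$, the groups $\Hom(F,\cO[i])$ can be computed on $X\setminus B$. There $S$ is a closed submanifold. By Lemma \ref{app2}, the complex $R\mathcal Hom(L_S,\cO)$ has on $X\setminus B$ a single cohomology sheaf $\mathcal H$, in degree $n-d$. Thus
$$\Hom(F,\cO[i])=H^{\,i-n-(k-d)}(X\setminus B,\mathcal H).$$
This proves (i). It also proves (iii) for $k>d$, since then $T(F)=0$.

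If $k=d$, then $T(F)$ is the space of sections of $\mathcal H$. A nonzero $\xi\in T(F)$ thus has nonzero restriction to some coordinate polydisc $V\subset X\setminus B$ in which $S$ is a coordinate subspace and $L$ is constant. By Lemma \ref{app2}, $\xi|_V$ pairs nontrivially with a class in $H^0_c(V,F\otimes\cO)$. Extending this class by zero proves (iii).

By Lemma \ref{dev}, it remains to consider a distinguished triangle $F_1\to F\to F_2\xrightarrow{+1}$ in which $F_1$ and $F_2$ satisfy (i)--(iii). The long exact sequences give (i) and (ii) for $F$. Suppose that $\xi\in T(F)$ annihilates $T_c(F)$. By \eqref{nat}, its image in $T(F_1)$ annihilates $T_c(F_1)$, and so is zero. Hence $\xi$ comes from some $\xi_2\in T(F_2)$. The map $T_c(F)\to T_c(F_2)$ is onto, because $H^1_c(X,F_1\otimes\cO)=0$. By \eqref{nat} again, $\xi_2$ annihilates $T_c(F_2)$. So $\xi_2=0$ and $\xi=0$.
\end{proof}

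\begin{proof}[Proof of Theorem \ref{det}]
Consider the first triangle in \eqref{trunc}. Proposition \ref{upper}, applied to $F''[1]$, gives $\Hom(F'',\cO[i])=0$ for $i\ge n$. Hence
\begin{equation}\label{iso}
T(F)\xrightarrow{\ \cong\ }T(F').
\end{equation}
If $\xi\in T(F)$ annihilates $T_c(F)$, then its image in $T(F')$ annihilates $T_c(F')$. That image is zero by Proposition \ref{lower}, so $\xi=0$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Approximation and solvability with compact support}

We return to the setting of the introduction. Since $X$ is Stein, $A$ is the common zero set of finitely many nonzero functions $g_1,\dots,g_m\in\cO(X)$. Let $\mathcal U$ be the Stein covering of $X\setminus A$ by the sets $\{g_a\ne0\}$. For $I=(a_0,\dots,a_q)$ put $g_I=g_{a_0}\cdots g_{a_q}$. Call an alternating holomorphic cochain $c=(c_I)$ \emph{meromorphic} if, for some $\ell$, all the $g_I^\ell c_I$ extend holomorphically to $X$.

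\begin{proposition}\label{runge}
The meromorphic cocycles are dense in $Z^q(\mathcal U,E)$ for every $q\ge0$.
\end{proposition}

This is a global form of a theorem of Mebkhout. On a domain in $\CC^n$, let $\cD$ be the sheaf of holomorphic differential operators. Let $\cD^\infty$ be the sheaf of operators of infinite order $P=\sum b_\alpha\partial^\alpha$, where $(\alpha!\,|b_\alpha|)^{1/|\alpha|}\to0$ locally uniformly. By the Cauchy estimates, the series $Ph$ converges locally uniformly wherever $h$ is holomorphic. We use the following results, in which $g\not\equiv0$ is holomorphic and $j$ is the inclusion of $\{g\neq0\}$.

\begin{enumerate}
\item[(D1)] $\cO[1/g]$ is a coherent $\cD$-module (Kashiwara \cite{K}).
\item[(D2)] $\cD^\infty$ is flat over $\cD$, and $R\Gamma_\Delta\cO_{X\times X}\cong\cD^\infty[-n]$ (\cite{SKK}; see also \cite[Chapter 3]{Bj}).
\item[(D3)] The map $\cD^\infty\otimes_{\cD}\cO[1/g]\to j_*j^{-1}\cO$, $P\otimes h\mapsto Ph$, is an isomorphism (Mebkhout \cite{M}).
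\end{enumerate}

\begin{proof}[Proof of Proposition \ref{runge}]
The maps used in Section \ref{red} also act continuously on cocycles and preserve meromorphic ones. So we may assume that $X$ is a pseudoconvex domain in $\CC^n$ and that $E$ is trivial of rank one.

Let $\mathcal Z$ and $\mathcal Z^\infty$ be the sheaves on $X$ of meromorphic and of holomorphic $q$-cocycles. Thus $\mathcal Z$ is the kernel of the coboundary map on $\bigoplus_I\cO[1/g_I]$, and $\mathcal Z^\infty(X)=Z^q(\mathcal U,\cO)$. By (D1), $\mathcal Z$ is $\cD$-coherent. By (D2) and (D3),
$$\mathcal Z^\infty=\cD^\infty\otimes_\cD\mathcal Z .$$
Bounding the order of the poles exhibits $\mathcal Z$ as an increasing union of coherent $\cO$-modules.

Fix an $\cO(X)$-convex compact set $K$. By Theorem A and compactness, finitely many global meromorphic cocycles $c^1,\dots,c^{r_0}$ generate $\mathcal Z$ over $\cD$ on a Stein neighborhood of $K$. The kernel of the resulting map $\cD^{r_0}\to\mathcal Z$ is again $\cD$-coherent. It is also an increasing union of coherent $\cO$-modules, obtained by bounding the order of the operators. Repeating the argument, we find a Stein neighborhood $V$ of $K$ and an exact sequence on $V$
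$$\cD^{r_{2n}}\to\dots\to\cD^{r_0}\to\mathcal Z\to0 .$$
It stays exact after tensoring with $\cD^\infty$. Let $\mathcal R_k\subset(\cD^\infty)^{r_k}$ be the kernels in the new sequence.

For $i>0$ we have $H^i(V,\cD^\infty)=H^{n+i}_\Delta(V\times V,\cO)=0$, by the covering used in Proposition \ref{upper}. Since $V$ has real dimension $2n$, it follows that
$$H^1(V,\mathcal R_0)\cong H^{2n+1}(V,\mathcal R_{2n})=0 .$$
Thus every $c\in Z^q(\mathcal U,\cO)$ can be written over $V$ as $\sum_kP_kc^k$, with $P_k\in\cD^\infty(V)$.

Truncate the series $P_k$, and approximate the finitely many remaining coefficients on $K$ by elements of $\cO(X)$, using the Oka--Weil theorem. Each $\partial^\alpha c^k$ is a global meromorphic cocycle. We therefore obtain global meromorphic cocycles that approximate $c$ on any given compact subsets of the sets $K\cap\{g_I\ne0\}$. As $K$ can be taken arbitrarily large, the proposition follows.
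\end{proof}

Put $|g|^2=\sum|g_a|^2$. Call a smooth form $w$ on $X\setminus A$ \emph{moderate} if, for some $k$, the function $|g|^k|w|$ is bounded on $K\setminus A$ for every compact $K\subset X$.

\begin{lemma}\label{mod}
The moderate $\db$-closed forms are dense in the space of $\db$-closed forms in $\cE^{p,q}(X\setminus A,E)$.
\end{lemma}

\begin{proof}
Changing $E$, we may take $p=0$. Pull back, by $[g_1:\dots:g_m]$, a partition of unity subordinate to the standard covering of $\PP^{m-1}$. The resulting functions $\lambda_a$ satisfy $|g|\le C|g_a|$ on $\supp\lambda_a$, and $|g||\db\lambda_a|$ is locally bounded on $X$. Up to sign, the Dolbeault isomorphism is induced by the continuous map
$$c\longmapsto w_c=\sum_{a_0,\dots,a_q}c_{a_0\dots a_q}\,\lambda_{a_0}\,\db\lambda_{a_1}\wedge\dots\wedge\db\lambda_{a_q}.$$
The form $w_c$ is moderate if $c$ is meromorphic. Every closed form can be written as $w_c+\db v$. Approximate $c$ by Proposition \ref{runge}, and $v$ by forms with compact support in $X\setminus A$.
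\end{proof}

\begin{proof}[Proof of Theorem \ref{formal}]
We use the cut-off and duality argument of \O vrelid and Vassiliadou \cite[Section 4]{OV}. Let $w\in\cE^{n-p,n-q}(X\setminus A,E^*)$ be closed and moderate, with $|w|\le C|g|^{-k}$ on $K\setminus A$. By the \L ojasiewicz inequality, $d_A^{\,s}\le C|g|$ on $K$ for some $s$. Fix $N\ge2s(k+1)$. Then $|u_N||w|/|g|$ is integrable on $K\setminus A$.

Let $\chi$ be a smooth function equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty)$, and put $\chi_\nu=\chi(\nu|g|)$. The form $\db\chi_\nu$ is supported in $\{|g|\le1/\nu\}$, and $|\db\chi_\nu|\le C/|g|$ on $K$ with $C$ independent of $\nu$. The form $\chi_\nu u_N\wedge w$ has compact support in $X\setminus A$. Hence, for large $\nu$,
$$\int f\wedge w=\int\chi_\nu\,\db u_N\wedge w=-\int\db\chi_\nu\wedge u_N\wedge w .$$
The last integral tends to zero by dominated convergence. By Lemma \ref{mod}, $f$ therefore annihilates the whole kernel of
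$$\db:\cE^{n-p,n-q}(X\setminus A,E^*)\to\cE^{n-p,n-q+1}(X\setminus A,E^*).$$

This operator has closed range by Theorem \ref{main}. By the open mapping theorem, $\db v\mapsto\int f\wedge v$ is a continuous linear form on its range. Extend it by the Hahn--Banach theorem. Up to sign, the extension is a current $u$ with compact support in $X\setminus A$ such that $\db u=f$. Currents and smooth forms compute the same cohomology with compact supports, so $u$ can be chosen smooth.
\end{proof}

\section{Proof of Theorem \ref{proj}}

Put $m=n+1$ and $R=\CC[z_1,\dots,z_m]$. Let $U\subset\CC^m\setminus\{0\}$ be the preimage of $\PP^n\setminus A$. Its complement in $\CC^m$ is algebraic, so the $R$-modules $M_q=H^q(U,\cO)$ are separated by Theorem \ref{main}. The remaining difficulty is that the pull-back of $E$ need not extend to a vector bundle across the origin. We first prove an analytic counterpart of Lyubeznik's finiteness theorem for Bass numbers \cite{L}.

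\begin{lemma}\label{bass}
If $N_0$ is an $R$-module of finite length supported at the origin, then $\Ext^a_R(N_0,M_q)$ is finite dimensional for all $a$ and $q$.
\end{lemma}

\begin{proof}
We apply Section 3 on $\CC^m$ to $F=\CC_U[m-q]$, with the notation of \eqref{trunc}. Proposition \ref{lower}(i) gives $\Hom(F''',\cO[i])=0$ for $i\le m$. Together with \eqref{iso}, this yields $R$-linear isomorphisms
$$M_q=T(F)\cong T(F')\cong T(P).$$
By Propositions \ref{upper} and \ref{lower}(i), $\Hom(P,\cO[i])=0$ for $i\neq m$.

The Koszul complex of $z_1,\dots,z_m$ on $\cO$ resolves the skyscraper sheaf $\CC_{\{0\}}$. Applying $R\Hom(P,\cdot)$, we see that the Koszul complex of $z_1,\dots,z_m$ on $M_q$ computes, up to a shift, the groups $\Hom(P,\CC_{\{0\}}[i])$. These are dual to the stalks $\mathcal H^{-i}(P)_0$, and so are finite dimensional. This proves the lemma for $N_0=R/(z_1,\dots,z_m)$. The general case follows by induction on the length.
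\end{proof}

\begin{lemma}\label{tor}
Let $N$ be a finitely generated $R$-module, locally free away from the origin. Then $\Tor^R_k(N,M_q)$ is finite dimensional for $k>0$.
\end{lemma}

\begin{proof}
Since $N$ has a finite free resolution,
$$N\otimes^L_RM_q\cong R\Hom_R(R\Hom_R(N,R),M_q).$$
So $\Tor_k^R(N,M_q)$ has a finite filtration whose graded pieces are subquotients of the groups $\Ext^a_R(\Ext^{a+k}_R(N,R),M_q)$, $a\ge0$. For $k>0$ the modules $\Ext_R^{a+k}(N,R)$ have finite length and are supported at the origin. Apply Lemma \ref{bass}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{proj}]
Let $\tau:U\to\PP^n\setminus A$ be the projection. By GAGA, the pull-back of $E$ to $\CC^m\setminus\{0\}$ is associated with a finitely generated torsion free $R$-module $N$, locally free away from the origin.

A finite free resolution of $N$ gives an exact sequence of vector bundles on $U$, which splits smoothly. Taking Dolbeault complexes, we get a spectral sequence
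$$E_2^{-k,q}=\Tor^R_k(N,M_q)\ \Longrightarrow\ H^{q-k}(U,\tau^*E).$$
By Lemma \ref{tor}, the natural map $e:N\otimes_RM_q\to H^q(U,\tau^*E)$ has finite dimensional cokernel.

Generators of $\Hom_R(N,R)$ define an injection $\alpha:N\to R^s$, whose cokernel $N'$ is locally free away from the origin. It induces a continuous map $\alpha_*:H^q(U,\tau^*E)\to M_q^s$. The kernel of $\alpha_*\circ e=\alpha\otimes1$ is $\Tor_1^R(N',M_q)$, which is finite dimensional. Hence $\ker\alpha_*$ is finite dimensional.

Since $M_q^s$ is separated, the closure of zero in $H^q(U,\tau^*E)$ lies in $\ker\alpha_*$. Thus the range of $\db$ has finite codimension in its closure. A continuous operator between Fr\'echet spaces with range of finite codimension has closed range. So $H^q(U,\tau^*E)$ is separated.

Finally, $\tau$ is a principal $\CC^*$-bundle, so small balls have Stein preimages and
$$H^q(U,\tau^*E)=H^q(\PP^n\setminus A,\tau_*\tau^*E).$$
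Averaging over the unit circle splits the inclusion $E\to\tau_*\tau^*E$. Hence the continuous map $\tau^*:H^q(\PP^n\setminus A,E)\to H^q(U,\tau^*E)$ is injective, and its source is separated.
\end{proof}

\section{Remarks on the hypotheses}

\noindent{\bf Singular spaces.} Col\c{t}oiu and Diederich constructed a normal Stein threefold $Y$ with one singular point, and a hypersurface $H\subset Y$, such that $H^1(Y\setminus H,\cO)$ is not separated; see \cite[Section 4]{C}. So smoothness of $X$ cannot be dropped in Theorem \ref{main}. Embedding $Y$ in some $\CC^n$, we also see that $E$ cannot be replaced by an arbitrary coherent sheaf.

\medskip\noindent{\bf Projective manifolds.} The following example is of a classical type; see \cite{Kaz}. Let $\gamma(z,w)=(2z,\lambda w)$, where $|\lambda|=1$, $\lambda$ is not a root of unity, and $|\lambda^{k}-1|^{1/k}\to0$ along an infinite set $J$ of positive integers. The quotient $Y=(\CC^*)^2/\langle\gamma\rangle$ is the complement of two curves in a projective ruled surface. The group $H^1(Y,\cO)$ is the cokernel of $\gamma^*-1$ on $\cO((\CC^*)^2)$. The entire function $\sum_{k\in J}(\lambda^k-1)w^k$ lies in the closure of the range of $\gamma^*-1$, but not in the range. So $\PP^n$ cannot be replaced by an arbitrary projective manifold in Theorem \ref{proj}.

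\medskip\noindent{\bf Other quotients.} The last paragraph of Section 5 applies to any principal bundle with reductive structure group, if one averages over a maximal compact subgroup. Grassmannians and smooth complete toric varieties are bases of such bundles, with total space Zariski open in an affine space. Theorem \ref{main} therefore shows that $H^q(Y,L)$ is separated whenever $Y$ is Zariski open in one of these varieties and $L$ is a line bundle on the whole variety. Indeed, the pull-back of $L$ to the total space is algebraic, hence trivial.

\section{Appendix}

We prove the two lemmata used in Proposition \ref{lower}. Let $V=V_1\times V_2\subset\CC^d\times\CC^c$ be a polydisc centered at the origin, with $d+c=n$ and coordinates $(w,t)$. Put $\Sigma=V_1\times\{0\}$. The symbol $\cO_X|_S$ denotes the sheaf of germs of holomorphic functions on $X$ at the points of $S$.

\begin{lemma}\label{app1}
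Let $S$ be a locally closed complex submanifold of $X$ of dimension $d$, and $L$ a local system on $S$. Then $H^j_c(S,L\otimes\cO_X|_S)=0$ for $j>d$.
\end{lemma}

\begin{proof}
On $V$, let $\mathcal A^k$ be the sheaf of smooth forms of degree $k$ in $d\overline w_1,\dots,d\overline w_d$ whose coefficients are holomorphic in $t$. By the Dolbeault lemma with parameters,
$$0\to\cO_V\to\mathcal A^0\to\dots\to\mathcal A^d\to0$$
is exact. The restrictions $\mathcal A^k|_\Sigma$ are modules over the smooth functions of $w$, hence fine. So the assertion holds for every open subset of $S$ contained in such a chart.

If it holds for open sets $W_1$, $W_2$ and $W_1\cap W_2$, then it holds for $W_1\cup W_2$, by the Mayer--Vietoris sequence with compact supports. By induction it holds for finite unions of charts. Cohomology with compact supports commutes with increasing unions of open sets, so it holds for $S$.
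\end{proof}

\begin{lemma}\label{app2}
We have $H^i_\Sigma(V,\cO)=0$ for $i\ne c$, and $\CC_\Sigma[d]$ is detected on $V$.
\end{lemma}

\begin{proof}
For $c=0$ this follows from Theorem B and the fact that a function orthogonal to all test forms is zero. Let $c\ge1$, and cover $V\setminus\Sigma$ by the $c$ Stein sets $\{t_a\neq0\}$. Laurent expansion in the \v Cech complex gives the first assertion. It also describes the surjection
$$b:H^{c-1}(V\setminus\Sigma,\cO)\to H^c_\Sigma(V,\cO)=T(\CC_\Sigma[d]).$$
The class of a cocycle $h=\sum_{\alpha\in\mathbb Z^c}h_\alpha(w)t^\alpha$ lies in $\ker b$ exactly when $h_\alpha=0$ for every $\alpha$ with all entries negative. Up to sign, $b$ is composition with the morphism $\beta$ in the triangle
$$\CC_\Sigma[d]\xrightarrow{\ \beta\ }\CC_{V\setminus\Sigma}[d+1]\to\CC_V[d+1]\xrightarrow{+1}.$$

Suppose that $\xi=b[h]\ne0$. Choose such an $\alpha$ and a point $w_0$ with $h_\alpha(w_0)\neq0$. Evaluation of this Laurent coefficient at $w_0$ is a continuous linear form on $H^{c-1}(V\setminus\Sigma,\cO)$, since the \v Cech and Dolbeault topologies agree. By the Hahn--Banach theorem it is given by a $\db$-closed current with compact support, and hence by a class $\eta'\in H^{d+1}_c(V\setminus\Sigma,\cO)$.

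This linear form vanishes on the image of $H^{c-1}(V,\cO)$. By Serre duality on the polydisc, the image of $\eta'$ in $H_c^{d+1}(V,\cO)$ is zero. So $\eta'=\beta_*\eta$ for some $\eta\in T_c(\CC_\Sigma[d])$, and \eqref{nat} gives $\langle\xi,\eta\rangle=\pm h_\alpha(w_0)\ne0$.
\end{proof}

\end{document}
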